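\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Jacobi's bound for three differential equations in three unknowns}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\trdeg}{\operatorname{tr.deg}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
Jacobi's bound estimates the number of constants in the solution of $n$ ordinary differential equations in $n$ unknowns by the tropical determinant of the matrix of their orders. Ritt proved it in 1935 for linear systems and for $n=2$. In this paper we prove it for $n=3$, for every component of finite order of three non-zero differential polynomials, with no assumption of regularity and no restriction on the orders. The main step is a principal ideal theorem for a class of differential local rings. For arbitrary $n$ we obtain an improvement of the bounds of Ritt and Greenspan.
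\end{abstract}

\maketitle

\section{Introduction}

The most basic invariant of a system of ordinary differential equations is its order, that is, the number of arbitrary constants on which its solutions depend. When the system is solved for the highest derivatives, the order can be read off from the equations. A general system is not of this form, and it may have singular solutions along which the linearized equations carry no information. Jacobi \cite{ja} proposed an upper bound which depends only on the orders in which the unknowns occur in the equations.

Let us recall the precise formulation, which is due to Ritt \cite{r35}, \cite{r50}. Let $K$ be an ordinary differential field of characteristic zero and let $f_1,\ldots,f_n$ be non-zero elements of the ring $K\{x_1,\ldots,x_n\}$ of differential polynomials. A \emph{component} of the system is a minimal prime $P$ over the differential ideal generated by the $f_i$. Its \emph{order} $\ord P$ is the transcendence degree of its residue field over $K$. Let $a_{ij}$ be the order of $f_i$ in $x_j$, with $a_{ij}=-\infty$ if $x_j$ does not occur in $f_i$. The \emph{Jacobi number} of the system is
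$$J=\max_{\sigma\in S_n}\ \sum_{i=1}^n a_{i\sigma(i)},$$
and Jacobi's problem asks whether $\ord P\leq J$ holds for every component of finite order. This is the strong form of the problem. In the weak form, $-\infty$ is replaced by $0$.

The following is the classical answer for a small number of unknowns.

\begin{prop}[Ritt \cite{r35}]
Jacobi's bound holds for $n\leq 2$.
\end{prop}

For $n\geq 3$ the known positive results put conditions on the equations. Ritt \cite{r35} treated linear systems, and Lando \cite{la} proved the weak form for systems of first order. Kondratieva, Mikhalev and Pankratiev \cite{kmp} proved the bound when the linearized equations are independent along the component; see also \cite{ol}. Dupuy and Zureick-Brown \cite{dz1} treated generically reduced components. Without such conditions one has Ritt's bound \cite{r50} and its refinement, the Greenspan bound \cite{c80}, both of which may be much larger than $J$. The problem is closely tied to the dimension conjecture, according to which a component of $r$ equations has differential codimension at most $r$ (\cite{c83}, \cite{dz2}).

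In this paper we settle the case $n=3$. As far as we know, this is the first value of $n$ beyond Ritt's for which the bound is obtained with no condition on the orders or on the singularities.

\begin{thm}[Theorem \ref{three}]
Let $f_1,f_2,f_3\in K\{x_1,x_2,x_3\}$ be non-zero, with Jacobi number $J$. Then every component $P$ of finite order satisfies $\ord P\leq J$. In particular, if $J=-\infty$, there is no component of finite order.
\end{thm}

The theorem comes from a statement about any number of equations and unknowns. Fix integers $\mu_1,\ldots,\mu_n$ and give $x_j^{(l)}$ the \emph{level} $l-\mu_j$. A prime differential ideal $P$ of codimension $c$ has \emph{jumping levels} $t_1\leq\cdots\leq t_c$, at which new relations appear in $P$ (Definition \ref{jump}). If $c=n$, then $\ord P=\sum\mu_j+\sum t_k$. The following controls the first jumping level and the last two.

\begin{thm}[Theorem \ref{levels}]
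Let $f_1,\ldots,f_r$ be non-zero, of levels at most $\lambda_1\leq\cdots\leq\lambda_r$, and let $P$ be a component of codimension $c$. Then $t_1\leq\lambda_1$ and $t_c\leq\lambda_r$. If $c\geq 2$, then $r\geq 2$ and $t_{c-1}\leq\lambda_{r-1}$.
\end{thm}

The inequalities for $t_1$ and $t_c$ are in substance those behind the bounds of Ritt and Greenspan. The new one is that for $t_{c-1}$. To prove it, we must cut by the last equation a differential variety which is in general not an affine space. For this purpose we extend Ritt's theorem on the components of a single differential polynomial in the following way.

\begin{thm}[Theorem \ref{pit}]
Let $(\cO,\fm)$ be a separated differential local $\bQ$-algebra whose associated graded ring is a differential polynomial ring in $d\geq 2$ unknowns of degree one over the residue field. Then $\fm$ is not the radical of the differential ideal generated by one element.
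\end{thm}

For arbitrary $n$ this gives a bound which contains those of Ritt and Greenspan.

\begin{cor}[Corollary \ref{general}]
With the notation above, if $n\geq2$, every component $P$ of finite order satisfies
$$\ord P\leq \sum_j\mu_j+\lambda_1+(n-2)\lambda_{r-1}+\lambda_r.$$
\end{cor}

We also show that the independence assumed in \cite{kmp} is needed only for $n-2$ of the equations, and that it can be replaced by a condition on dimensions (Corollary \ref{excess}). We make no claim about Jacobi's bound for unrestricted systems with $n\geq 4$, nor about the dimension conjecture (see Remark \ref{zero}).

\section{Preliminaries}

All rings are commutative and contain $\bQ$. A differential ring carries one derivation $a\mapsto a'$, and $a^{(l)}$ is the $l$-th derivative of $a$. We write $[f_1,\ldots,f_r]$ for the ideal generated by all the $f_i^{(l)}$. The minimal primes over a differential ideal are differential ideals (see \cite{ko}). By a \emph{differential local ring} we mean a local differential ring whose maximal ideal is a differential ideal. A sequence $z_0,z_1,\ldots$ in a ring is \emph{regular} if each $z_l$ is a non-zero-divisor modulo the preceding ones.

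We use the Jacobi number through its dual description.

\begin{prop}[Jacobi, Egerv\'ary \cite{eg}; see \cite{ol}]\label{dual}
Let $(a_{ij})$ be an $n\times n$ matrix with entries in $\bZ\cup\{-\infty\}$ and let $J=\max_\sigma\sum_i a_{i\sigma(i)}$. Then
$$J=\inf\Big\{\sum_i\lambda_i+\sum_j\mu_j\ \Big|\ \lambda_i,\mu_j\in\bZ,\ a_{ij}\leq\lambda_i+\mu_j\ \text{for all } i,j\Big\},$$
and the infimum is attained if $J\neq-\infty$.
\end{prop}

The statement is usually given for integer entries. The general case follows by replacing $-\infty$ with $-M$ and letting $M$ tend to infinity.

Next we recall the general component of an irreducible differential polynomial (\cite{r50}, \cite{ko}) in the form we need.

\begin{defn}
Let $L$ be a differential field and let $\Gamma\in L\{W\}=L\{W_1,\ldots,W_d\}$ with $\Gamma\notin L$. Choose an unknown $W_j$ occurring in $\Gamma$, and let $s$ be the order of $\Gamma$ in $W_j$. An irreducible factor of $\Gamma$ which involves $W_j^{(s)}$ is called a \emph{leading factor} of $\Gamma$.
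\end{defn}

\begin{lem}\label{gencomp}
Let $G$ be a leading factor of $\Gamma$, of multiplicity $m$. Then there is a prime differential ideal $\fp=\fp_G$ of $L\{W\}$ with the following properties:
\begin{enumerate}
\item[(i)] $G,G',G'',\ldots$ is a regular sequence in $L\{W\}_\fp$ and generates the maximal ideal;
\item[(ii)] $\Gamma=UG^m$ with $U\notin\fp$;
\item[(iii)] if $d\geq 2$, then $W_1\notin\fp$ or $W_2\notin\fp$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ be the polynomial ring over $L$ in all the variables $W_k^{(l)}$ except $W_j^{(s+1)},W_j^{(s+2)},\ldots$. It contains $\Gamma$, all factors of $\Gamma$, and $W_1,\ldots,W_d$. The separant $S=\partial G/\partial W_j^{(s)}\in B$ is non-zero and is not divisible by $G$. For $l\geq 1$ we have
$$G^{(l)}-S\,W_j^{(s+l)}\in B[W_j^{(s+1)},\ldots,W_j^{(s+l-1)}].$$
Hence $L\{W\}[1/S]$ is the polynomial ring over $B[1/S]$ in $G',G'',\ldots$. In this ring $G,G',G'',\ldots$ is a regular sequence. It generates a differential ideal whose quotient is the domain $(B/GB)[1/S]$. Let $\fp$ be the contraction of this ideal to $L\{W\}$. Then (i) holds and $\fp\cap B=GB$. The last equality gives (ii), and also (iii), because $G$ cannot divide both $W_1$ and $W_2$.
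\end{proof}

Our rings are not Noetherian, so we record the following elementary fact.

\begin{lem}\label{nzd}
Let $\theta$ be a non-zero-divisor of a ring $R$, and let $z_0,z_1,\ldots\in R$ form a regular sequence in $R/\theta R$. Then $\theta$ is a non-zero-divisor of $R/(z_0,z_1,\ldots)$.
\end{lem}

\begin{proof}
If $\theta a=z_0b$, then $b=\theta b_1$ for some $b_1$, and so $a=z_0b_1$. Thus $\theta$ is a non-zero-divisor of $R/(z_0)$. By induction the same holds for $R/(z_0,\ldots,z_l)$ for every $l$, and we pass to the direct limit.
\end{proof}

\section{Basic properties of the jumping levels}

In this section $A=K\{x_1,\ldots,x_n\}$, $P$ is a prime differential ideal of $A$, and $L$ is the fraction field of $A/P$. The material is a version, in terms of local rings, of the theory of characteristic sets and differential kernels (\cite{r50}, \cite{ko}, \cite{la}). We include the proofs, since we need to keep track of the levels.

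\begin{defn}
Fix $\mu=(\mu_1,\ldots,\mu_n)\in\bZ^n$. The \emph{level} of the variable $x_j^{(l)}$ is $l-\mu_j$. For $t\in\bZ$, let $A_t\subset A$ be the polynomial ring over $K$ in the variables of level at most $t$. The elements of $A_t$ are said to be of level at most $t$. We put $P_t=P\cap A_t$, denote by $L_t$ the fraction field of $A_t/P_t$, and define
$$e_t=\hgt P_t-\hgt P_{t-1}.$$
\end{defn}

Each $A_t$ has finitely many variables, $A_t=K$ for $t\ll 0$, and the derivation maps $A_t$ into $A_{t+1}$. For $f\in A_t$ we define the \emph{symbol} $\sigma_t(f)\in L^n$ as follows. Its $j$-th entry is the image in $L$ of $\partial f/\partial x_j^{(t+\mu_j)}$ if $t+\mu_j\geq 0$, and is $0$ otherwise. By the chain rule,
\begin{equation}\label{symbol}
\sigma_{t+1}(f')=\sigma_t(f).
\end{equation}
Let $\Sigma_t\subset L^n$ be the $L$-subspace spanned by $\sigma_t(P_t)$.

\begin{prop}\label{monotone}
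We have $\Sigma_t\subset\Sigma_{t+1}$ and $\dim_L\Sigma_t=e_t$. In particular, $0\leq e_t\leq e_{t+1}\leq n$, and $e_t=0$ for $t\ll0$.
\end{prop}

\begin{proof}
The inclusion follows from (\ref{symbol}). Let $n_t$ be the number of variables of level exactly $t$. Their images generate $L_t$ over $L_{t-1}$, and the ideal of relations among them is generated by the image of $P_t$. As the characteristic is zero,
$$\trdeg(L_t/L_{t-1})=\dim_{L_t}\Omega_{L_t/L_{t-1}}=n_t-\dim_L\Sigma_t.$$
On the other hand, the formula $\hgt P_t=\dim A_t-\trdeg(L_t/K)$ gives $e_t=n_t-\trdeg(L_t/L_{t-1})$.
\end{proof}

\begin{defn}\label{jump}
The eventual value $c$ of $e_t$ is called the \emph{codimension} of $P$. The integers
$$t_k=\min\{t\mid e_t\geq k\}\qquad(1\leq k\leq c)$$
are called the \emph{jumping levels} of $P$ with respect to $\mu$.
\end{defn}

Thus $t_k\leq t$ if and only if $k\leq e_t$, and
\begin{equation}\label{height}
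\hgt P_t=\sum_{s\leq t}e_s=\sum_{k\leq e_t}(t-t_k+1).
\end{equation}

\begin{prop}\label{order}
For $t\gg0$ we have
$$\trdeg(L_t/K)=(n-c)(t+1)+\sum_{j=1}^n\mu_j+\sum_{k=1}^c t_k.$$
In particular, $P$ has finite order if and only if $c=n$, and in this case
$$\ord P=\sum_{j=1}^n\mu_j+\sum_{k=1}^n t_k.$$
\end{prop}

\begin{proof}
Subtract (\ref{height}) from $\dim A_t=\sum_j(t+\mu_j+1)$.
\end{proof}

\begin{rem}\label{codim}
Two choices of $\mu$ give filtrations of $A$ which agree up to a bounded shift. So $c$ does not depend on $\mu$, and $n-c$ is the usual differential dimension of $P$. Since $c=\lim_{t\to\infty}\hgt P_t/t$, a smaller prime differential ideal has smaller or equal codimension.
\end{rem}

The following notion is close to Johnson's regularity of differential local algebras \cite{jo}. If $(\cO,\fm)$ is a differential local ring, the derivation preserves every power of $\fm$. Therefore $\gr_\fm\cO=\bigoplus_i\fm^i/\fm^{i+1}$ is a differential algebra over the differential field $\cO/\fm$.

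\begin{defn}\label{free}
A differential local ring $(\cO,\fm)$ is \emph{free of rank $d$} if $\bigcap_i\fm^i=0$ and there are $w_1,\ldots,w_d\in\fm$ such that the homomorphism
$$(\cO/\fm)\{W_1,\ldots,W_d\}\longrightarrow\gr_\fm\cO,\qquad W_k^{(l)}\longmapsto w_k^{(l)}\bmod\fm^2,$$
is an isomorphism. We call $w_1,\ldots,w_d$ \emph{parameters} of $\cO$.
\end{defn}

Such a ring is a domain, and it is a field if and only if $d=0$. Note that we do not ask $\cO$, or its completion, to contain a differential subfield mapping onto $\cO/\fm$.

\begin{prop}\label{envelope}
For every $s\in\bZ$ there is a prime differential ideal $Q_s$ of the local ring $A_P$ such that the following hold:
\begin{enumerate}
\item[(i)] $P_s\subset Q_s$;
\item[(ii)] $A_P/Q_s$ is free of rank $c-e_s$;
\item[(iii)] $Q_s\cap A$ has codimension $e_s$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{monotone} we can choose $g_k\in P_{t_k}$ $(1\leq k\leq c)$ so that, for every $t$, the symbols $\sigma_{t_k}(g_k)$ with $k\leq e_t$ form a basis of $\Sigma_t$. Let $\cO_t=(A_t)_{P_t}$. This is a regular local ring, and $A_P=\bigcup_t\cO_t$. We claim that
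\begin{equation}\label{rsp}
\{\,g_k^{(l)}\mid 1\leq k\leq c,\ 0\leq l\leq t-t_k\,\}
\end{equation}
is a regular system of parameters of $\cO_t$.

These elements lie in $P_t$, and by (\ref{height}) their number is $\dim\cO_t$. So it is enough to see that their differentials in $\Omega_{A_t/K}\otimes_{A_t}L$ are linearly independent. For each $u\leq t$, the differentials of the elements $g_k^{(u-t_k)}$ $(k\leq e_u)$ involve only variables of level at most $u$. By (\ref{symbol}), their parts of level $u$ are the independent vectors $\sigma_{t_k}(g_k)$. The matrix of the differentials is thus block triangular, with independent rows in each diagonal block. This proves the claim.

Define $Q_s$ as the ideal of $A_P$ generated by all $g_k^{(l)}$ with $k\leq e_s$ and $l\geq 0$. It is a differential ideal, and the claim for $t=s$ gives (i).

Let $\overline\cO_t$ be the quotient of $\cO_t$ by those elements of (\ref{rsp}) for which $k\leq e_s$. Then $A_P/Q_s=\varinjlim\overline\cO_t$. Each $\overline\cO_t$ is a regular local ring with
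$$\gr\overline\cO_t=L_t\big[\,W_k^{(l)}\ \big|\ e_s<k\leq c,\ 0\leq l\leq t-t_k\,\big],$$
where $W_k^{(l)}$ is the class of $g_k^{(l)}$. The maps $\gr\overline\cO_t\to\gr\overline\cO_{t+1}$ are the natural inclusions. Hence the maps $\overline\cO_t\to\overline\cO_{t+1}$ preserve the order of an element with respect to the maximal ideal, and in particular they are injective. It follows that $A_P/Q_s$ is separated, with associated graded ring $L\{W_{e_s+1},\ldots,W_c\}$. This proves (ii) and shows that $Q_s$ is prime.

By the injectivity just shown, $Q_s\cap\cO_t$ is the kernel of $\cO_t\to\overline\cO_t$. For $t\geq s$ its height is $\sum_{k\leq e_s}(t-t_k+1)$, which gives (iii).
\end{proof}

\section{Deformations}

In this section we prove the principal ideal theorem. We deform a free differential local ring to its tangent cone, and show that a general component of the initial form of an equation lifts along the deformation.

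\begin{thm}\label{pit}
Let $(\cO,\fm)$ be a differential local ring which is free of rank $d\geq 2$. Then $\sqrt{[g]}\neq\fm$ for every $g\in\fm$.
\end{thm}

When $\cO$ is a localization of a differential polynomial ring, this is Ritt's theorem that the components of one non-zero differential polynomial have codimension one (\cite{r50}, \cite[Chapter IV]{ko}). The general case rests on the following lemma. Its statement is modelled on the leading coefficient theorem of Hillman and Ritt (see \cite[Chapter IV]{ko}), and its proof on Ritt's use of the Newton polygon. The classical argument substitutes fractional power series for the unknowns. Here the deformation need not be trivial, so instead we localize at each step and pass to a new residue field.

\begin{lem}\label{lift}
Let $R$ be a differential ring and $\varepsilon\in R$ a non-zero-divisor with $\varepsilon'=0$. Assume that $R/\varepsilon R=L\{W_1,\ldots,W_d\}$ as differential rings, where $L$ is a differential field and $d\geq1$. Denote reduction modulo $\varepsilon$ by a bar. Let $g\in R$ with $\overline g\notin L$, let $G$ be a leading factor of $\overline g$, and let $b\in R$ with $\overline b\notin\fp_G$. Then
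$$\varepsilon^N b\notin[g]\qquad\text{for every } N\geq 0.$$
\end{lem}

\begin{proof}
Let $m\geq 1$ be the multiplicity of $G$ in $\overline g$. Suppose that the lemma fails. Among all counterexamples, over all rings $R$, take one for which $(m,N)$ is smallest in the lexicographic order. We will construct a smaller one.

\medskip
{\bf Step 1}: Localization.

Replace $R$ by its localization at the inverse image of $\fp_G$, and let $y\in R$ be a lift of $G$. Then $\varepsilon$ is still a non-zero-divisor. By Lemma \ref{gencomp}, (i), the maximal ideal of $R$ is the differential ideal
$$\fn=(\varepsilon,y,y',y'',\ldots),$$
and $y,y',y'',\ldots$ is a regular sequence in $R/\varepsilon R$. Let $L_1=R/\fn$, which is a differential field. Now $b$ is a unit, so
\begin{equation}\label{member}
\varepsilon^N\in[g].
\end{equation}
As $[g]\subset\fn$, we have $N\geq1$. By Lemma \ref{gencomp}, (ii), we can write $g=uy^m+\varepsilon g_0$ with a unit $u$ and $g_0\in R$.

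\medskip
{\bf Step 2}: The first slope.

For a finitely supported sequence $\alpha=(\alpha_0,\alpha_1,\ldots)$ of non-negative integers, put $y^\alpha=\prod_l(y^{(l)})^{\alpha_l}$ and $|\alpha|=\sum_l\alpha_l$. An element of $\fn^k$ is a finite $R$-linear combination of distinct monomials $\varepsilon^iy^\alpha$ with $i+|\alpha|=k$, and the terms whose coefficients are not units lie in $\fn^{k+1}$. Applying this to $g_0$ successively for $k=0,\ldots,m-1$, we obtain
\begin{equation}\label{expansion}
g=uy^m+\sum_{(i,\alpha)\in\Lambda}u_{i\alpha}\,\varepsilon^iy^\alpha+\varepsilon h.
\end{equation}
Here $\Lambda$ is a finite set of pairs with $i\geq1$, the $u_{i\alpha}$ are units, and $h\in\fn^m$. Define
$$\rho=\min\Big(\{1\}\cup\Big\{\frac{i}{m-|\alpha|}\ \Big|\ (i,\alpha)\in\Lambda,\ |\alpha|<m\Big\}\Big),$$
and write $\rho=a/q$ with coprime integers $1\leq a\leq q$. Then
\begin{equation}\label{slope}
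qi+a|\alpha|\geq am\qquad\text{for all }(i,\alpha)\in\Lambda.
\end{equation}
Let $\Lambda_0\subset\Lambda$ be the subset on which equality holds. For $(i,\alpha)\in\Lambda_0$, the integer $m-|\alpha|$ is a positive multiple of $q$, and $i$ is determined by $\alpha$. If $q>1$, then $\rho<1$, and so $\Lambda_0\neq\emptyset$.

\medskip
{\bf Step 3}: The weighted blow-up.

Let $\widetilde R=R[\theta]/(\theta^q-\varepsilon)$ with $\theta'=0$. This ring is free over $R$, so $\theta$ is a non-zero-divisor in it, and $\widetilde R/\theta\widetilde R=R/\varepsilon R$. With a new differential unknown $Y$, define
$$R_1=\widetilde R\{Y\}\big/\big(\theta^aY^{(l)}-y^{(l)}\ \big|\ l\geq0\big).$$
The ideal is differential, so $R\to R_1$ is a homomorphism of differential rings. Modulo $\theta$ the generators of this ideal are $-y,-y',\ldots$, which form a regular sequence in $(R/\varepsilon R)\{Y\}$. By Lemma \ref{nzd}, $\theta$ is a non-zero-divisor of $R_1$. We also have
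$$R_1/\theta R_1=L_1\{Y\}$$
as differential rings.

Since $a\leq q$, we have $\fn R_1\subset\theta^aR_1$, and hence $\varepsilon h\in\theta^{am+1}R_1$. By (\ref{expansion}) and (\ref{slope}), the image of $g$ in $R_1$ is $\theta^{am}g_1$, where $g_1\in R_1$ reduces modulo $\theta$ to
\begin{equation}\label{newform}
\Gamma_1=vY^m+\sum_{(i,\alpha)\in\Lambda_0}v_{i\alpha}Y^\alpha\in L_1\{Y\}.
\end{equation}
Here $v,v_{i\alpha}\in L_1\setminus\{0\}$ are the residues of $u,u_{i\alpha}$. The monomials in (\ref{newform}) are distinct, and $vY^m$ is the only term of the highest degree $m$. In particular $\Gamma_1\notin L_1$. Let $G_1$ be a leading factor of $\Gamma_1$ and $m_1$ its multiplicity. Comparing degrees, we get $m_1\leq m$.

From (\ref{member}) and $\theta'=0$ it follows that $\theta^{qN}\in\theta^{am}[g_1]$. Cancelling powers of $\theta$, we obtain
$$\theta^{N_1}\in[g_1],\qquad N_1=\max\{qN-am,\,0\}.$$
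Thus $(R_1,\theta,g_1,G_1)$, with $b=1$, is again a counterexample, and its pair is $(m_1,N_1)$.

\medskip
{\bf Step 4}: The pair has decreased.

If $q=1$, then $a=1$. As $N\geq 1$, we have $N_1<N$, while $m_1\leq m$.

If $q>1$, we claim that $m_1<m$. Otherwise $G_1$ has degree one and $\Gamma_1$ is a scalar multiple of $G_1^m$. Looking at the terms of degree $m$, we see that $\Gamma_1=v(Y+\gamma)^m$ for some $\gamma\in L_1$. But $\Gamma_1$ has no term of degree $m-1$, because $q$ divides $m-|\alpha|$ on $\Lambda_0$. Since the characteristic is zero, $\gamma=0$. Then $\Gamma_1=vY^m$, which contradicts $\Lambda_0\neq\emptyset$.

In both cases $(m_1,N_1)<(m,N)$, contrary to the choice of the counterexample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pit}]
Let $w_1,\ldots,w_d$ be parameters of $\cO$ and let $L=\cO/\fm$. As $\cO$ is a domain and not a field, we may assume that $g\neq0$. Then there is $\nu\geq1$ with $g\in\fm^\nu\setminus\fm^{\nu+1}$. Consider the deformation to the tangent cone,
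$$R=\cO[\varepsilon,\ \fm\varepsilon^{-1}]\subset\cO[\varepsilon,\varepsilon^{-1}],\qquad\varepsilon'=0.$$
It is a differential subring, because $\fm$ is a differential ideal. The element $\varepsilon$ is a non-zero-divisor of $R$, and
$$R/\varepsilon R=\gr_\fm\cO=L\{W_1,\ldots,W_d\}.$$
The element $\widetilde g=g\varepsilon^{-\nu}\in R$ reduces to the initial form of $g$, a non-zero form of degree $\nu$. Let $G$ be a leading factor of this form. By Lemma \ref{gencomp}, (iii), there is an index $k$ with $W_k\notin\fp_G$.

Suppose that $w_k^N\in[g]$ in $\cO$ for some $N$, and put $b=(w_k\varepsilon^{-1})^N\in R$. Then
$$\varepsilon^Nb=w_k^N\in[\widetilde g],\qquad \overline b=W_k^N\notin\fp_G.$$
This contradicts Lemma \ref{lift}. Therefore $w_k\in\fm\setminus\sqrt{[g]}$.
\end{proof}

\section{Systems in few unknowns}

In this section we prove Jacobi's bound for $n=3$, and then see what the argument gives for larger $n$. We keep the notation of Section 3.

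\begin{thm}\label{levels}
Fix $\mu\in\bZ^n$ and integers $\lambda_1\leq\cdots\leq\lambda_r$. Let $f_i\in A_{\lambda_i}$ $(1\leq i\leq r)$ be non-zero, and let $P$ be a component of $f_1,\ldots,f_r$, with codimension $c$ and jumping levels $t_1\leq\cdots\leq t_c$. Then the following hold:
\begin{enumerate}
\item[(i)] $c\geq1$ and $t_1\leq\lambda_1$;
\item[(ii)] $t_c\leq\lambda_r$;
\item[(iii)] if $c\geq2$, then $r\geq 2$ and $t_{c-1}\leq\lambda_{r-1}$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $0\neq f_1\in P_{\lambda_1}$, we have $\hgt P_{\lambda_1}\geq1$. By (\ref{height}) this means $e_{\lambda_1}\geq1$, which is (i).

For the other two statements, note that the minimality of $P$ gives
\begin{equation}\label{minimal}
\sqrt{[f_1,\ldots,f_r]A_P}=PA_P.
\end{equation}
Take $s=\lambda_r$ in Proposition \ref{envelope}. The prime differential ideal $Q_s$ contains all the $f_i$, so $Q_s=PA_P$ by (\ref{minimal}). Hence the rank $c-e_s$ of $A_P/Q_s$ is zero, which is (ii).

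Next let $s$ be any integer such that $f_1,\ldots,f_{r-1}\in A_s$. These polynomials and their derivatives vanish in $\cO=A_P/Q_s$. Let $g\in\cO$ be the image of $f_r$. By (\ref{minimal}), the maximal ideal of $\cO$ is $\sqrt{[g]}$. As $\cO$ is free of rank $c-e_s$, Theorem \ref{pit} yields
$$c-e_s\leq1.$$
If $r=1$, we may take $s\ll0$ and obtain $c\leq1$. If $r\geq2$, we take $s=\lambda_{r-1}$ and obtain $e_{\lambda_{r-1}}\geq c-1$. This proves (iii).
\end{proof}

\begin{thm}\label{three}
Let $f_1,f_2,f_3\in K\{x_1,x_2,x_3\}$ be non-zero, with Jacobi number $J$. Then every component $P$ of finite order satisfies $\ord P\leq J$. In particular, if $J=-\infty$, there is no component of finite order.
\end{thm}

\begin{proof}
Let $\lambda_i,\mu_j$ be any integers with $a_{ij}\leq\lambda_i+\mu_j$ for all $i,j$. These inequalities say that $f_i\in A_{\lambda_i}$ for the levels defined by $\mu$. After renumbering the equations we may assume that $\lambda_1\leq\lambda_2\leq\lambda_3$. As $P$ has finite order, its codimension is $3$. Theorem \ref{levels} gives
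$$t_1\leq\lambda_1,\qquad t_2\leq\lambda_2,\qquad t_3\leq\lambda_3.$$
Therefore, by Proposition \ref{order},
$$\ord P=\sum_j\mu_j+\sum_kt_k\leq\sum_j\mu_j+\sum_i\lambda_i.$$
By Proposition \ref{dual}, the infimum of the right hand side is $J$.
\end{proof}

The same three inequalities apply to three equations in any number of unknowns.

\begin{cor}
Let $f_1,f_2,f_3\in K\{x_1,\ldots,x_n\}$ be non-zero, of orders at most $s_1,s_2,s_3$, and let $P$ be a component of differential dimension $n-3$. Then the Kolchin polynomial of $P$ is $(n-3)(t+1)+h$ with $h\leq s_1+s_2+s_3$.
\end{cor}

\begin{proof}
For $\mu=0$ and $t\gg0$, the value of the Kolchin polynomial is $\trdeg(L_t/K)$. Apply Proposition \ref{order} and Theorem \ref{levels}.
\end{proof}

Next we consider components of finite order for arbitrary $n$.

\begin{cor}\label{general}
Under the assumptions of Theorem \ref{levels}, let $n\geq2$ and let $P$ have finite order. Then $r\geq 2$ and
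$$\ord P\leq\sum_j\mu_j+\lambda_1+(n-2)\lambda_{r-1}+\lambda_r.$$
\end{cor}

\begin{proof}
We have $c=n$, and $t_k\leq t_{n-1}\leq\lambda_{r-1}$ for $2\leq k\leq n-1$. Add the inequalities for $t_1$ and $t_n$ and use Proposition \ref{order}.
\end{proof}

\begin{rem}
Take for $\mu_j$ the largest order in which $x_j$ occurs in the system, and take the $\lambda_i$ as small as possible, so that $\lambda_r=0$. Then Ritt's bound is $\sum\mu_j$ and the Greenspan bound is $\sum\mu_j+\lambda_1$. Corollary \ref{general} adds the term $(n-2)\lambda_{r-1}\leq0$, and it allows every other choice of $\mu$ as well.
\end{rem}

\begin{exmp}
Let $n=3$, and suppose that $f_i$ has order $s_i$ in each unknown, where $s_1\leq s_2\leq s_3$. Ritt's bound is $3s_3$, the Greenspan bound is $s_1+2s_3$, and Theorem \ref{three} gives $s_1+s_2+s_3$. The last value is attained by $f_i=(\ell_i^{(s_i)})^2$, where $\ell_1,\ell_2,\ell_3$ are general linear forms in $x_1,x_2,x_3$ with rational coefficients. In this example all the linearized equations vanish along the component.
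\end{exmp}

For $n\geq4$, Theorem \ref{levels} leaves only $t_2,\ldots,t_{n-2}$ to be estimated. The following gives two sufficient conditions for this.

\begin{cor}\label{excess}
Let $f_1,\ldots,f_n\in K\{x_1,\ldots,x_n\}$ be non-zero, with $J\neq-\infty$, and let $P$ be a component of finite order. Choose $\lambda_i,\mu_j$ attaining the infimum in Proposition \ref{dual}, and number the equations so that $\lambda_1\leq\cdots\leq\lambda_n$. Assume that for each $k$ with $2\leq k\leq n-2$ one of the following holds:
\begin{enumerate}
\item[(a)] every component of $f_1,\ldots,f_k$ contained in $P$ has codimension at least $k$;
\item[(b)] the differentials $df_i^{(l)}\in\Omega_{A/K}\otimes_AL$ $(1\leq i\leq k,\ l\geq0)$ are linearly independent over $L$.
\end{enumerate}
Then $\ord P\leq J$.
\end{cor}

\begin{proof}
By Proposition \ref{order} and Theorem \ref{levels}, it is enough to show that $t_k\leq\lambda_k$ for $2\leq k\leq n-2$. Put $s=\lambda_k$. We have to prove $e_s\geq k$.

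The prime differential ideal $Q_s\cap A\subset P$ contains $f_1,\ldots,f_k$, and it has codimension $e_s$ by Proposition \ref{envelope}. It contains a component of $f_1,\ldots,f_k$, whose codimension is at most $e_s$ by Remark \ref{codim}. This settles case (a).

In case (b), for $t\geq s$ the elements $f_i^{(l)}$ with $i\leq k$ and $l\leq t-s$ are part of a regular system of parameters of $(A_t)_{P_t}$, and they lie in $Q_s$. Hence $\hgt(Q_s\cap A_t)\geq k(t-s+1)$. Dividing by $t$ and letting $t\to\infty$, we obtain $e_s\geq k$.
\end{proof}

\begin{rem}\label{zero}
The polynomials in Theorem \ref{three} may be reducible, dependent or repeated. The assumption that they are non-zero is used for the inequality $t_1\leq\lambda_1$. If $f_1=0$ were allowed, we would have $J=-\infty$, and the statement would become the dimension conjecture for two equations in three unknowns. Our argument does not address that question, since Theorem \ref{pit} concerns a single equation. This is also the reason why the method does not give $t_{n-2}\leq\lambda_{n-2}$ for $n\geq 4$ without a hypothesis such as those of Corollary \ref{excess}.
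\end{rem}

\end{document}
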